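\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\pf}{\noindent\textit{Proof.} }

\begin{document}

\title{Quantization of semistable Lagrangian sheaves\\ on hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
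Let $M$ be a projective hyperk\"ahler variety of dimension $2n$ with a deformation quantization $\cO_h$. Let $E$ be a slope semistable sheaf supported on an irreducible Lagrangian subvariety, with arbitrary singularities and nilpotents. We show that $E$ can be quantized if and only if the class $\widehat{A}(M)\exp(-c(\cO_h))ch(E)$ is concentrated in degree $2n$. A similar criterion holds for reducible supports. The sheaves which satisfy it are Cohen--Macaulay, obey a Kodaira--Nakano vanishing theorem, and deform with $M$ as long as the symplectic class vanishes on their support. The proof uses a wildly ramified Brauer class to quantize $M$ at a $p$-th root of unity.
\end{abstract}

\section{Introduction}

Let $M$ be a hyperk\"ahler variety of dimension $2n$, that is, a simply connected smooth complex projective variety such that $H^0(M,\Omega^2)$ is spanned by a symplectic form $\omega$. A quantization of $M$ is a sheaf $\cO_h$ of flat complete $\C[[h]]$-algebras deforming $\cO_M$, whose commutator is $h$ times the Poisson bracket modulo $h^2$. It has a Deligne--Fedosov class \cite{D2}, \cite{BK1}
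$$
c(\cO_h)=h^{-1}\omega+\omega_0+h\omega_1+\ldots\in H^2(M,\C)((h)).
$$
A quantization of a coherent sheaf $E$ is a coherent $\cO_h$-module $E_h$, flat over $\C[[h]]$, with $E_h/hE_h\simeq E$; see \cite{KS}. The basic problem, stated in the introduction of \cite{Ba}, is to find necessary and sufficient conditions for $E_h$ to exist.

\bigskip\noindent
There is a general necessary condition. Let $v(E)=ch(E)\sqrt{td_M}$ be the Mukai vector, with components $v_i(E)\in H^{2i}(M,\Q)$. The class $\sqrt{td_M}$ is denoted by $\widehat A(M)$ in \cite{Ba}. If $E$ is quantizable then
$$
\tau(E)=v(E)\exp(-c(\cO_h))
$$
vanishes in degrees above $2n$. Baranovsky \cite{Ba} proved this for vector bundles on smooth coisotropic subvarieties. The extension to arbitrary sheaves is due to Baranovsky and Ginzburg \cite{BG}; see also Section 3 of \cite{MSY}, where it is applied to Lagrangian fibrations.

Sufficient conditions are known for vector bundles on a smooth Lagrangian subvariety \cite{DS}, \cite{BGKP}, \cite{BC}. There the problem amounts to finding a twisted flat connection, and for semistable bundles nonabelian Hodge theory \cite{Si} supplies one. These results rest on a standard local model for $E$. No such model exists when the support is singular or nonreduced, and then even local quantizability is unclear.

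\bigskip\noindent
We prove that for semistable sheaves with Lagrangian support the necessary condition is also sufficient, whatever the singularities. Fix a very ample class $H$ and a class $D\in\NS(M)_\Q$, and put $v^D(E)=v(E)e^{-D}$. Call $E$ \textit{$D$-semistable} if it is pure of dimension $n$ and the slope
$$
\mu^D(E)=\int v^D_{n+1}(E)H^{n-1}\Big/\int v_n(E)H^n
$$
does not increase on passing to a nonzero subsheaf. For $D=0$ this is the usual slope semistability. A closed subset is Lagrangian if it has pure dimension $n$ and $\omega$ vanishes on its smooth locus.

\begin{theorem}\label{main}
Let $E$ be a $D$-semistable sheaf with Lagrangian support $L$. Assume that $c(\cO_h)-D$ restricts to zero in $H^2(L,\C)((h))$. Then the following are equivalent:

(a) $E$ admits a quantization over $\cO_h$;

(b) $E$ admits a quantization modulo $h^2$;

(c) $\tau(E)$ is concentrated in degree $2n$.
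\end{theorem}
If the coefficients of $c(\cO_h)$ are transcendental classes, the assumption holds with $D=0$ for every $L$. If $L$ is irreducible, the assumption can be dropped.

\begin{corollary}\label{irred}
Let $\cO_h$ be any quantization of $M$, and let $E$ be a pure slope semistable sheaf whose support is an irreducible Lagrangian subvariety. Then $E$ can be quantized if and only if $\tau(E)$ is concentrated in degree $2n$.
\end{corollary}
This covers, for instance, all torsion free sheaves of rank one on an integral Lagrangian subvariety. The proof also shows that the numerical condition has strong geometric consequences.

\begin{theorem}\label{second}
Let $E,E'$ be $D$-semistable sheaves with Lagrangian supports $L,L'$, such that $v^D(E)$ and $v^D(E')$ are concentrated in degree $2n$.

(1) $E$ is Cohen--Macaulay.

(2) $\Ext^i(E,E'\otimes\cL)=0$ for $i>n$ and every ample line bundle $\cL$.

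(3) If $c(\cO_h)-D$ vanishes on $L\cup L'$, the quantizations can be chosen so that each $\Ext^i_{\cO_h}(E_h,E'_h)$ is a free $\C[[h]]$-module with reduction $\Ext^i(E,E')$. If $E=E'$ one can take $E_h=E'_h$.

(4) $E$ extends to a flat family of sheaves over the whole locus, in the formal deformation space of $M$, where the class of the symplectic form restricts to zero on $L$.
\end{theorem}
Part (4) is an analogue for sheaves of the theorems of Voisin \cite{Vo} on smooth Lagrangians and of Lehn \cite{Le} on Lagrangians with simple normal crossings. For the comparison of classical and quantum $\Ext$ groups in the case of smooth Lagrangians, see \cite{Ml}.

\bigskip\noindent
The strategy is arithmetic. View $M$ as a variety over a $p$-adic field. For suitable $p$ there is a transcendental Brauer class whose wild ramification along the special fibre is $\omega$. Its maximal orders are locally quantum tori at a $p$-th root of unity $\zeta$, and they glue to a quantization of the special fibre with Planck constant $\zeta-1$. On the generic fibre, modules over this quantization are twisted sheaves, and the twist is trivial on every Lagrangian subvariety for topological reasons. Hence the generic and special fibres of the moduli stack of modules have the same singularities. A count of associated points then shows that this stack, and each of its natural strata, is flat. Finally we transport flatness to $\cO_h$ by twisting with locally constant gerbes.

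\bigskip\noindent
\textbf{Remarks.} (i) Twisting followed by semistable reduction plays the role of one step of the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ} and Langer \cite{La2}. Arapura \cite{Ar} used that flow to prove vanishing theorems, and Esnault and Groechenig \cite{EG} combined it with a count of rigid objects. The Azumaya property of quantizations in characteristic $p$ is due to Bezrukavnikov and Kaledin \cite{BK2}; see also \cite{BKTV}. It requires $\omega$ to be locally exact, which fails at the primes we use. This is why we work in mixed characteristic.

(ii) The proof applies equally when $\cO_h$ is an algebroid, such as the canonical quantization with class $h^{-1}\omega$.

(iii) We prove nothing about unstable sheaves, or about coisotropic supports of dimension greater than $n$. On the latter the Brauer class has no reason to split.

\bigskip\noindent
Section 2 contains preliminaries and a numerical criterion for flatness. In Section 3 we construct the quantization at a root of unity. In Section 4 we study twists of the universal deformation of $M$ in characteristic zero. The two are compared in Section 5, where the theorems are proved.

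\section{Preliminaries and notation.}

\subsection{Cohomology of Lagrangian subvarieties.}

Put $\langle x,y\rangle=\int xyH^{2n-2}$ on $H^2(M)$, and let $T\subset H^2(M,\Z)$ be the orthogonal complement of $\NS=\NS(M)$. Then $T_\Q$ is the smallest Hodge substructure whose complexification contains $\omega$.

\begin{lemma}\label{lagr}
Let $L\subset M$ be closed of pure dimension $n$, and let $\gamma$ be a combination of the classes of all its components with positive coefficients.

(1) $L$ is Lagrangian if and only if $\omega\gamma=0$. In this case $T$ maps to zero in $H^2(L,\Q)$.

(2) If $L$ is an irreducible Lagrangian and $x\in H^2(M,\C)$ satisfies $x\gamma=0$, then $x|_L=0$.
\end{lemma}
\pf This is clear for $n=1$. For $n\geq2$ let $\widetilde L$ be a resolution. The integral of $\omega\bar\omega H^{n-2}$ over a component of $\widetilde L$ is nonnegative, and is zero only if $\omega$ vanishes there. The restriction maps from $H^2(M)$ to $H^2(L)$ and to $H^2(\widetilde L)$ have the same kernel \cite[8.2.7]{D1}, and it is a Hodge substructure. This gives (1). In (2) we may now assume $x\in\NS_\Q$. Then $xH^{n-1}$ and $x^2H^{n-2}$ have degree zero on $L$, so $x$ is numerically trivial on $L$ by \cite[9.6.3]{Kl}. Hence it vanishes on $\widetilde L$. $\square$

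\subsection{Algebroids and the first order condition.}\label{algebroids}

By a \textit{deformation} of $\cO_M$ over a nilpotent thickening of the base we mean a deformation as an algebroid \cite{Ko}. It is given by flat deformations $A_i$ of the algebras of functions on the members of a cover, gluing isomorphisms $G_{ij}$, and units $c_{ijk}$ reducing to $1$. These satisfy $G_{ij}G_{jk}=G_{ik}\,Ad(c_{ijk})$ and the cocycle condition. Zariski, \'etale and analytic covers lead to the same deformations and the same coherent modules, by d\'evissage and GAGA.

The extensions of a deformation along a square zero ideal are permuted simply transitively by the tensor product of this ideal with
$$
HH^2(M)=H^0(\Lambda^2T_M)\oplus H^1(T_M)\oplus H^2(\cO_M),
$$
provided the deformation is trivial modulo the annihilator of the ideal. Here we use $HH^1(M)=0$. The same holds for reductions of $M$ in characteristic $p>2$ with the same Hodge numbers.

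We write a first order class as $(h,t,s)$. The commutator is $h\pi$, where $\pi=\omega^{-1}$, and we use $\pi$ to view $t$ as a class in $H^1(\Omega^1)$. The opposite algebroid has class $(-h,t,-s)$. One can change the identification of the special fibre with $\cO_M$ so that the reduction of every module is tensored with a line bundle $\cL$. We fix signs so that this operation is
\begin{equation}\label{shift}
t\mapsto t+h\,c_1(\cL).
\end{equation}
With the conventions of \cite{Ba}, the algebra $\cO_h/h^2$ has $t=h\omega_0^{1,1}$.

Write $t\cdot\cL\in H^2(\cO)$ for the contraction of $t$ with $c_1(\cL)$. For a commutative deformation it is the obstruction to extending $\cL$. This pairing is a nonzero multiple of the Beauville--Bogomolov form $(\,,)$, so the classes $t\cdot\cL$ determine the $\NS$-component of $t$.

\begin{lemma}\label{first}
In Theorem \ref{main} we have $\tau(E)=v^D(E)$, and (b) implies (c).
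\end{lemma}
\pf The class $v(E)$ is supported on $L$, so it is annihilated by $c(\cO_h)-D$ and by $\bar\omega$. If $E$ lifts to a first order deformation, the class of the deformation acts by zero in $\Ext^2(E,E)$, see \cite{To}, \cite{Lo}. Its contraction with $v(E)$ therefore vanishes \cite{Ma}, \cite{Be}; the Todd correction used there only changes $s$. Up to a scalar and a multiple of $\bar\omega$, contraction with $(1,t,s)$ is $e^t\circ\iota_\pi\circ e^{-t}$, the normalization being forced by (\ref{shift}). Hence $\iota_\pi v^D(E)=0$. But $\iota_\pi:\Omega^i\to\Omega^{i-2}$ is a split injection for $i>n$. $\square$

\subsection{Stacks of modules and their strata.}\label{strata}

We shall use nilpotent deformations, and also the algebroid of Section 3. In both cases the coherent modules flat over the base form an algebraic stack, locally of finite presentation. This follows from Artin's criteria just as for coherent sheaves \cite[Theorem A and Section 8]{Ha}. Indeed, such modules are locally perfect. So $\RHom(F,F')$ is a perfect complex on the base which commutes with base change, and for $F=F'$ it governs automorphisms, deformations and obstructions. Effectivity follows from Grothendieck's existence theorem by d\'evissage in the nilpotent case, and from Lemma \ref{exist} in the other.

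Let $\fX$ be an open substack of the stack of tuples $(F_1,\ldots,F_m)$ of such modules over a base $B$. Consider two operations which replace a closed substack $\fZ\subset\fX$ by a smaller one.

\begin{enumerate}
\item Represent $\RHom(F_a,F_b)$ locally by a complex $(C^\bullet,d)$ of free modules, and impose the vanishing of the minors of $d^{i-1}\oplus d^i$ of size $rk\,C^i-j+1$. This ideal does not depend on $C^\bullet$, see \cite{BW}.
\item For a smooth chart $U\to\fZ$ of relative dimension $e$, impose the vanishing of the Fitting ideal $Fit_{j+e}(\Omega^1_{U/B})$. This does not depend on the chart.
\end{enumerate}
A finite sequence of such operations is a \textit{type}, and the result of applying it to $\fX$ is the \textit{stratum} of that type. Strata commute with base change. The formal neighbourhood of a point in a stratum is determined by the deformation functor of the point, together with the complexes $\RHom$.

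\begin{lemma}\label{smooth}
Let $B=\C$ and $x\in\fX(\C)$. There is a stratum through $x$ which is smooth at $x$, and on which all the complexes $\RHom(F_a,F_b)$ have locally free cohomology near $x$.
\end{lemma}
\pf Apply the first operation to complexes which are minimal at $x$, with $j=rk\,C^i$. This makes all their differentials zero. Now write the complete local ring of a chart as $\C[[z_1,\ldots,z_r]]/\mathfrak b$ with $\mathfrak b\subset(z)^2$. If $\mathfrak b\neq0$, imposing $Fit_{r-1}$ adds to $\mathfrak b$ the partial derivatives of its elements. The ideal stays proper and its order drops. After finitely many steps the embedding dimension drops, and we conclude by induction on $r$. $\square$

\subsection{A numerical criterion for flatness.}

An \textit{associated component} of a stack $\fZ$ is the closure of an associated point $z$ of $\cO_\fZ$. Its multiplicity is the length of $H^0_z(\cO_{\fZ,z})$, computed on a smooth chart. For $\fZ$ of finite type over an algebraically closed field, let $a_d(\fZ)$ be the sum of the multiplicities of the associated components of dimension $d$. It is the total multiplicity in dimension $d$ of the largest subsheaf of $\cO_\fZ$ of dimension at most $d$.

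\begin{lemma}\label{count}
Let $\fo$ be a complete discrete valuation ring with algebraically closed residue field $k$ and fraction field $K$ of characteristic zero. Let $\fZ$ be an algebraic stack, locally of finite type over $\fo$, with $\fZ_k$ of finite type. Let $a'_d$ be the sum of the multiplicities of those $d$-dimensional associated components of $\fZ_{\overline K}$ whose closure meets the special fibre. If $a'_d\geq a_d(\fZ_k)$ for all $d$, then $\fZ$ is flat over $\fo$.
\end{lemma}
\pf We may assume that $\fZ$ has finite type and, after enlarging $K$, that these components are defined over $K$. Let $\varpi$ be a uniformizer. Suppose that the $\varpi$-power torsion $\mathcal T\subset\cO_\fZ$ is nonzero, of dimension $d$. Let $\mathcal N\supset\mathcal T$ be the largest subsheaf whose generic fibre has dimension at most $d$.

The sheaves $\cO_\fZ/\mathcal N$ and $\mathcal N/\mathcal T$ are flat over $\fo$. Hence $\mathcal N_k$ is a subsheaf of $\cO_{\fZ_k}$, and is an extension of $(\mathcal N/\mathcal T)_k$ by $\mathcal T_k$. Both have dimension at most $d$. Every component counted by $a'_d$ has a nonempty special fibre of dimension $d$, so $(\mathcal N/\mathcal T)_k$ has total multiplicity at least $a'_d$. By Nakayama's lemma $\mathcal T_k$ has positive multiplicity. Thus $a_d(\fZ_k)>a'_d$, a contradiction. $\square$

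\section{Quantization at a root of unity.}

\subsection{Statement.}

In this section $p>2$, $k=\overline{\mathbb F}_p$ and $W=W(k)$. We are given a smooth projective $W$-scheme $\cM$, and an isomorphism $\overline{W[1/p]}\simeq\C$ which identifies its geometric generic fibre with $M$. We assume the following.

\begin{enumerate}
\item[(A1)] The special fibre $M_k$ has the same Hodge numbers as $M$ and carries a closed nondegenerate 2-form. All line bundles on $M$ come from $\cM$.
\item[(A2)] $H^*(M,\Z)$ has no $p$-torsion, and $\langle\,,\rangle$ is perfect on $H^2(M,\Z_p)$ and on $\NS\otimes\Z_p$. Some $2n-2$ members of $|H|$ cut out a surface $\Sigma$, smooth over $W$, such that integration over $\Sigma_k$ pairs $H^0(M_k,\Omega^2)$ and $H^2(M_k,\cO)$ perfectly.
\item[(A3)] Frobenius is nonzero on $H^2(M_k,\cO)$.
\end{enumerate}
Let $M_0$ be the $k$-scheme $(M_k,\cO^{1/p})$, and let $Fr:M_0\to M_k$ be the natural map. The $p$-th power identifies $M_0$ with $M_k$ as an abstract scheme. We use this identification to transport line bundles and classes in $H^{2i}(\Q_\ell(i))$, $\ell\neq p$, from $M$ to $M_0$. Then $Fr^*\cL=\cL^p$, and $Fr_*$ acts on $H^{2i}$ by $p^{2n-i}$. Let $\Psi$ act on $H^{2i}$ by $p^{n-i}$.

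We denote by $K$ a finite extension of $W[1/p]$ containing a primitive $p$-th root of unity $\zeta$. It has ring of integers $\fo$, uniformizer $\varpi$ and valuation $\nu$, with $\nu(p)=1$. Let $\fa\subset\fo$ be the ideal of elements with $\nu\geq1/p$. We shall enlarge $K$ finitely many times.

\begin{proposition}\label{root}
For $K$ large enough there is an algebroid $\cA$ on $\cM_\fo$, given \'etale locally by finite flat $\cO_{\cM_\fo}$-algebras, and an equivalence $\cA/\varpi\simeq\cO_{M_0}$, with the following properties.

(1) Modules over $\cA_K$ are the sheaves twisted by a $\mu_q$-gerbe, $q=p^{n+1}$, whose geometric class lies in $T\otimes\mu_q$.

(2) If $F$ is an $\fo$-flat coherent module over $\cA$ or $\cA^{op}$, with reduction $F_0$ on $M_0$, then $v(F_K)=\Psi v(F_0)$.

(3) The deformation $\cA/\fa$ is trivial. The class $(h,t,s)$ of $\cA/\fa^2$ satisfies
$$
\nu(h)=\frac1{p-1},\qquad \nu(t\cdot\cL)>\frac1{p-1}\quad\text{for all }\cL\in\NS.
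$$
\end{proposition}
In (2) the Chern character of a twisted sheaf is taken in the rational cohomology of the gerbe, which is that of $M$.

\subsection{A wildly ramified class.}

Let $i$ and $j$ be the inclusions of the special and generic fibres in $\cM_\fo$, and put $\mathcal H^m=i^*R^mj_*\mu_p^{\otimes m}$. We recall from Bloch and Kato \cite[1.4, 1.4.1]{BlK} that $\mathcal H^m$ is generated by symbols and has a finite filtration $U^r$. The quotient $gr^0$ is $\Omega^m_{\log}\oplus\Omega^{m-1}_{\log}$. Each $gr^r$ with $r>0$ is $\Omega^{m-1}$, or $d\Omega^{m-1}\oplus d\Omega^{m-2}$, or zero.

For $m=2$, the projection $\sigma:\mathcal H^2\to\Omega^2_{\log}$ sends a symbol of units $\{a,b\}$ to $d\log a\wedge d\log b$. Its kernel is generated by $U^1$ and the symbols $\{a,\varpi\}$. Modulo these symbols, $gr^r$ for $r>0$ is the image of $\Omega^1$ under
\begin{equation}\label{symbols}
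x\,d\log y\mapsto\{1+\varpi^rx,y\}.
\end{equation}
The map $\sigma$ commutes with extensions of $K$ and is Galois invariant.

Under a full ordinarity assumption, classes as in the next lemma appear in \cite{BlK} and \cite{BN}.

\begin{lemma}\label{wild}
The group $H^2(M_k,\Z_p)$ is free on one generator $e$, and $e$ maps into $T\otimes\Z_p$. For $K$ large there is $\alpha\in H^2(M_K,\mu_p^{\otimes2})$, with geometric class in $T\otimes\mu_p^{\otimes2}$, such that $\sigma(\alpha)$ is nondegenerate.
\end{lemma}
\pf We have $H^1(\cO)=H^3(\cO)=0$. So the first claim follows from (A3) and the Artin--Schreier sequence. Since $H^0(\Omega^1)=0$, all global sections of the graded pieces of $\mathcal H^1$ come from $K^\times$. Hence $K^\times\to H^0(\mathcal H^1)$ is onto, and the Leray differential $H^0(\mathcal H^1)\to H^2(M_k,\Z/p)$ vanishes. This holds for every $K$, so $e$ is nonzero in $H^2(M,\Z/p)$.

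Suppose that $x\in H^2(M_K,\Z/p^r)$ vanishes \'etale locally along $M_k$. Then $xe|_\Sigma$ lies in the third step of the Leray filtration. That step is zero, because $\Sigma_k$ has $p$-cohomological dimension at most 2. So $\langle x,e\rangle=0$. Taking $x=c_1(\cL)$ we get $e\in T\otimes\Z_p$.

By (A2) we can choose $\alpha$, with class in $T\otimes\mu_p^{\otimes2}$, such that $\langle\alpha,e\rangle\neq0$. Its image in $H^0(\mathcal H^2)$ is then nonzero. The Cartier operator is dual to Frobenius, so (A2) and (A3) give $H^0(d\Omega^1)=0$. As $H^0(\Omega^1)=0$ too, $\sigma$ is injective on $H^0(\mathcal H^2)$. Thus $\sigma(\alpha)$ is a nonzero multiple of the symplectic form. $\square$

\bigskip\noindent
Fix an element $\iota$ of the absolute Galois group of $W[1/p]$ with cyclotomic character $-1$. Replacing it by its prime-to-$p$ part, we may assume that its order in every finite quotient is prime to $p$. Averaging $\alpha$ over $\iota$ does not change $\sigma(\alpha)$. So we take $K$ Galois and assume that $\iota\alpha=\alpha$.

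\begin{lemma}\label{darboux}
For $K$ large, $\cM_\fo$ is covered by affine \'etale open sets $Spec\,R$, defined over $W$, on whose generic fibres $\alpha=\sum_{i=1}^n\{a_i,b_i\}$, where the units $a_i,b_i\in R$ are \'etale coordinates.
\end{lemma}
\pf First we write $\sigma(\alpha)=\sum d\log a_i\wedge d\log b_i$ in the complete local ring of a closed point of $M_k$. Choose $a_i,b_i$ with value 1 so that the equality holds at the point. The difference $\delta$ of the two sides is fixed by the Cartier operator $C$. Give the coordinates and their differentials weight one. Since $C$ divides weights by $p$, it kills the lowest homogeneous term of $\delta$. This term is therefore exact, and can be written as the lowest term of $\sum(df_i\wedge db_i+da_i\wedge dg_i)$. Replacing $a_i,b_i$ by $a_i(1+f_i),b_i(1+g_i)$ removes it, and the process converges.

The equation just solved is polynomial in the coefficients of $a_i,b_i$ with respect to a basis over the $p$-th powers. By Artin approximation it has a solution in the strict henselization.

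Lift this solution to $\cM_\fo$ and work modulo the symbols $\{a,\varpi\}$. The class $\alpha-\sum\{a_i,b_i\}$ lies in $U^1$. Suppose it lies in $U^r$. The forms $d\log a_i$, $d\log b_i$ are a basis of $\Omega^1$, so by (\ref{symbols}) the class is congruent modulo $U^{r+1}$ to
$$
\sum\{1+\varpi^rf_i,b_i\}+\{a_i,1+\varpi^rg_i\}.
$$
Multiplying $a_i,b_i$ by $1+\varpi^rf_i$, $1+\varpi^rg_i$ moves it into $U^{r+1}$. In the end only a symbol $\{a,\varpi\}$ is left, and it dies over $K(\varpi^{1/p})$. By properness, open sets which cover $M_k$ cover $\cM_\fo$. $\square$

\subsection{Maximal orders and their gluing.}

For \'etale coordinates $a_i,b_i\in R^\times$, let $A$ be the tensor product over $i$ of the $R$-algebras
$$
R\langle x_i,y_i\rangle/(x_i^p-a_i,\ y_i^p-b_i,\ y_ix_i-\zeta x_iy_i).
$$
We use a bar for reduction modulo $\varpi$. Then $\bar A=\bar R^{1/p}$, the commutator is $\zeta-1$ times a nondegenerate bracket, and $A_K$ is an Azumaya algebra of degree $p^n$. For the coordinates of Lemma \ref{darboux}, its Brauer class is that of a fixed $\mu_p$-gerbe $\mathcal G$ on $M_K$, of class $\pm\alpha\otimes\zeta^{-1}$.

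A \textit{standard bundle} over $Spec\,R$ is a $\mathcal G$-twisted vector bundle $V$ on the generic fibre such that $End(V)\simeq A_K$ for an algebra $A$ as above, together with a trivialization of the untwisted line bundle $\det V$. Standard bundles exist locally. For $f\in A$ the element $(\det f)^{p^n}$ is the determinant of multiplication by $f$ on $A$. Therefore
\begin{equation}\label{det}
\overline{\det f}=\bar f^{\,p^n}.
\end{equation}
For two standard bundles put
$$
P(V,V')=\{f:V\to V'\ |\ \det f\in R\}.
$$
By (\ref{det}) we have $P(V,V)=A$. Likewise, at each generic point of the special fibre $P(V,V')$ is free of rank one over $A$, generated by an element of least determinant valuation. So $P(V,V')$ is a finite reflexive $R$-module and an $(A',A)$-bimodule. Call $V$ and $V'$ \textit{compatible} if these least valuations are zero. This is always so after adjoining a $p^n$-th root of $\varpi$.

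\begin{lemma}\label{invertible}
If $V$ and $V'$ are compatible then, locally along the special fibre, $P=P(V,V')$ is generated over $A$ by an isomorphism $V\to V'$ whose determinant is a unit of $R$.
\end{lemma}
\pf The module $\bar P$ is torsion free of rank one over the regular ring $\bar A$. It suffices to show that it is locally free. Indeed, a lift of a generator then generates $P$, so it is an isomorphism, and its determinant is a unit at all primes of height one. Suppose that $\bar P$ is not locally free, and localize $R$ at a minimal prime where freeness fails. Then $A$ is local and $\dim\bar A\geq2$.

Let $\dim\bar A=2$. Then $\bar P$, and hence $P$, has a minimal free resolution of length one. By Nakayama's lemma $\Ext^1_A(P,P)\neq0$. This module is killed by a power of $\varpi$, since $P_K$ is projective. On the other hand, $\bar A'\to End_{\bar A}(\bar P)=\bar A$ is an $\bar R$-algebra endomorphism of $\bar R^{1/p}$, hence the identity. So all endomorphisms of $\bar P$ lift to $P$, and $\varpi$ is injective on $\Ext^1_A(P,P)$. This is a contradiction.

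Let $\dim\bar A\geq3$, and let $Y$ be the punctured spectrum of $R$. The $R$-module $P$ is locally free on $Y$, so $H^1(Y,P)$ has finite length. Also $\bar P\simeq\bar A$ on $Y$, so $H^1(Y,\bar P)=0$. Thus $\varpi$ is surjective on $H^1(Y,P)$, which must vanish. Then $P=H^0(Y,P)$ maps onto $H^0(Y,\bar P)\simeq\bar A$. So $\bar P$ is free, again a contradiction. $\square$

\bigskip\noindent
Since $\iota\alpha=\alpha$ and $\iota\zeta=\zeta^{-1}$, we can fix an equivalence $\iota^*\mathcal G\simeq\mathcal G^{-1}$. Then $V^\dagger=(\iota^*V)^\vee$ is a duality on standard bundles, and it induces the identity on $\bar R^{1/p}$. Choose standard bundles $V_i$ on a finite cover, and enlarge $K$ so that all the $V_i$ and $V_j^\dagger$ are compatible on overlaps. By Lemma \ref{invertible} the bimodules $P(V_j,V_i)$ are invertible. They glue the algebras $A_i$ to an algebroid $\cA$, whose modules on the generic fibre are the $\mathcal G$-twisted sheaves. The duality gives an equivalence
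\begin{equation}\label{dual}
\iota^*\cA\simeq\cA^{op}.
\end{equation}
\v Cech computations will be made on the $p$-adic completion, refining the cover when necessary (see \cite{A}).

\begin{lemma}\label{trivial}
There is an equivalence $\cA/\varpi\simeq\cO_{M_0}$ under which (\ref{dual}) reduces to the identity.
\end{lemma}
\pf Choose isomorphisms $g_{ij}:V_j\to V_i$ and $\beta_i:V_i\to V_i^\dagger$ as in Lemma \ref{invertible}. Define units by
$$
g_{ij}g_{jk}=g_{ik}c_{ijk},\qquad g_{ij}^\dagger\beta_ig_{ij}=\beta_jm_{ij},\qquad d_{ij}=\det g_{ij}.
$$
Let $\delta$ be the \v Cech differential. Then $\delta\bar m=\bar c^{\,2}$. By (\ref{det}), $\delta\bar d=\bar c^{\,p^n}$ and $\bar m^{p^n}\bar d^{-2}$ is a coboundary. Multiply $g$ by a lift of $\bar d^{-1}\bar m^{(p^n-1)/2}$. Then $\bar c$ becomes $1$, and $\bar m$ becomes $\bar m^{p^n}\bar d^{-2}$. After rescaling the $\beta_i$ we have $\bar m=1$ as well. $\square$

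\bigskip\noindent
We keep these choices. Note that $\bar d^{\,2}$ is now a coboundary in $\cO^\times_{M_k}$, namely that of $\overline{\det\beta}^{\,\pm1}$.

\subsection{A norm map and the first order class.}

\begin{lemma}\label{norm}
Let $A$ and $R$ be $p$-adically completed.

(1) The map $f\mapsto f^p$ is a ring homomorphism from $A$ to $R/p\subset A/p$.

(2) There is a homomorphism $N:A^\times\to R^\times$, compatible with isomorphisms of $R$-algebras, such that $N(f)\equiv f^p$ modulo $p$, $N(f)^{p^n}=(\det f)^p$, and $N(f)=f^p$ for $f\in R^\times$.

(3) If $\epsilon\in\fo$ and $0<\nu(\epsilon)<1/(p-1)$, then $N(1+\epsilon w)\equiv1+\epsilon^pw^p$ modulo $\epsilon^p\varpi$.
\end{lemma}
\pf By Jacobson's formula, $(f+g)^p-f^p-g^p$ is congruent modulo $p$ to a sum of $(p-1)$-fold commutators. These lie in $(\zeta-1)^{p-1}A=pA$. On monomials we have $(rx^Iy^J)^p=r^pa^Ib^J$, which is central and multiplicative. This gives (1).

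Let $pr:A\to R$ be the coefficient of the monomial $1$; it is $p^{-n}$ times the reduced trace. Write $f^p=z(1+pw)$ with $z\in R^\times$, and put
$$
N(f)=z\exp\big(pr\log(1+pw)\big).
$$
This does not depend on $z$, and has the three properties listed in (2). It follows that $N(fg)/N(f)N(g)$ is a torsion element of $1+pR$. So it equals $1$.

For (3), write $(1+\epsilon w)^p=1+\epsilon^pz+p\epsilon w'$, with $z\in R$ congruent to $w^p$ modulo $p$. Then use $\nu(p\epsilon)>\nu(\epsilon^p)$. $\square$

\bigskip\noindent
\textit{Proof of Proposition \ref{root}, parts (1) and (3).}

\medskip\noindent
\textit{Step 1.} We correct $\cA$ by a central twist. The units $N(c_{ijk})$ form a 2-cocycle with values in $1+\varpi\cO_\cM$. We have $N(c)^{2p^n}=\delta(d^2)^p$, and $\bar d^{\,2}$ is a coboundary. So the class of $N(c)$ is killed by $2p^n$.

Let $G_r$ be the sheaf $(1+\varpi\cO_\cM)/(1+\varpi^r\cO_\cM)$. Since $H^1(\cO)=H^3(\cO)=0$, there are exact sequences
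\begin{equation}\label{brauer}
0\to H^2(M_k,\cO)\to H^2(G_{r+1})\to H^2(G_r)\to0.
\end{equation}
The image of $e$ spans $H^2(M_k,\cO)$. So, as in \cite{AM}, the map $\lambda\mapsto\lambda^e$ is an isomorphism from $1+\varpi\fo$ to $\varprojlim H^2(G_r)$. Hence $N(c)$ has class $\lambda^e$ with $\lambda^{p^n}=1$.

Enlarge $K$ so that $\lambda^{-1}=\rho^p$ with $\rho\in\mu_q(K)$. By proper base change $e$ defines a $\Z/q$-gerbe on $\cM$. Twist $\cA$ by its image $\rho^e$. This twist is canonically trivial modulo $\varpi$ and is inverted by $\iota$, so (\ref{dual}) and Lemma \ref{trivial} persist. From now on $\cA$ denotes the twisted algebroid. It satisfies (1), because $e\in T\otimes\Z_p$. Moreover, $N(c)$ now has trivial class in every $H^2(G_r)$.

\medskip\noindent
\textit{Step 2.} We can arrange that $c\equiv1$ modulo $\zeta-1$. Suppose that $c=1+\epsilon w$ with $\nu(\epsilon)<1/(p-1)$. Then $\bar w$ is a 2-cocycle of $\cO_{M_0}$. By Lemma \ref{norm}(3) and (\ref{brauer}), $\bar w^p$ is a coboundary on $M_k$. This means that $\bar w$ is a coboundary on $M_0$. So a change of the $g_{ij}$ by units congruent to $1$ makes $c\equiv1$ modulo $\epsilon\varpi$, without changing the class of $N(c)$. After finitely many steps, $\cA/(\zeta-1)$ is the structure sheaf of a commutative deformation $\widetilde M$ of $M_0$.

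\medskip\noindent
\textit{Step 3.} Assume that $K$ contains a $p$-th root of a uniformizer of a field over which the coordinates $a_i,b_i$ are defined. Lemma \ref{norm}(1) then gives a homomorphism
$$
A/\fa\to\bar R\otimes_k(\fo/p)^p,
$$
where $(\fo/p)^p\simeq\fo/\fa$ is the subring of $p$-th powers. Both sides are flat over this ring and the map is bijective modulo its maximal ideal. So it is an isomorphism. These isomorphisms commute with all $R$-linear gluing maps. Together with Step 2, this shows that $\cA/\fa$ is trivial. The commutation relations give $\nu(h)=\nu(\zeta-1)=1/(p-1)$.

\medskip\noindent
\textit{Step 4.} Every $\cL\in\NS$ extends to $\widetilde M$. To see this, lift a cocycle of $\cL$ on $M_0$ to units $f_{ij}$ of the algebras $A_j$. Suppose that $\delta f=1+\epsilon w$ with $\nu(\epsilon)<1/(p-1)$. By Lemma \ref{norm}, the units $N(f_{ij})$ define a lift of $\cL|_{M_k}$ to $\cM\otimes\fo/\epsilon^p$, and the obstruction to extending it one step further is the class of $\bar w^p$. Since $H^1(\cO)=0$, this lift is the restriction of $\cL$, which does extend. So $\bar w$ is a coboundary and $f$ can be improved. Induction proves the claim.

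It follows that $t\cdot\cL$ is divisible by $\zeta-1$. By (\ref{dual}) we have $\iota t=t$. But $\iota$ acts by $-1$ on $(\zeta-1)\fo/(\zeta-1)\varpi\fo$. Hence $t\cdot\cL$ is divisible by $(\zeta-1)\varpi$. $\square$

\subsection{Mukai vectors and semistable reduction.}

\begin{lemma}\label{exist}
There is a coherent $\cA$-module $Q$ which locally has a free direct summand of rank one. Grothendieck's existence theorem holds for $\cA$-modules.
\end{lemma}
\pf Push the free module of rank one forward from a member $U$ of the cover. We get a quasi-coherent module whose restriction to $U$ maps onto the free module. It is the union of its coherent submodules, so one of them has the same property. Let $Q$ be the sum of these over the cover.

For a coherent formal module $F$, the evaluation map $Q\otimes\mathcal Hom(Q,F)\to F$ is onto, and $\mathcal Hom(Q,F)$ is an ordinary coherent sheaf. So $F$ has a presentation by sums of modules $Q(-mH)$. Maps between such modules algebraize by the usual existence theorem. $\square$

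\bigskip\noindent
\textit{Proof of Proposition \ref{root}, part (2).} Let $F,F'$ be perfect complexes of $\cA$-modules. Then $R\mathcal Hom_\cA(F,F')$ is a perfect complex on $\cM_\fo$. Its generic fibre is $R\mathcal Hom(F_K,F'_K)$ and its special fibre is $Fr_*R\mathcal Hom(F_0,F'_0)$. The two have the same Chern character, so Riemann--Roch for $Fr$ gives
$$
v(F_K)^\vee\, v(F'_K)=\Psi v(F_0)^\vee\cdot\Psi v(F'_0).
$$
Here $\vee$ is $(-1)^i$ on $H^{2i}$. Take $F=Q$, which has positive rank. We obtain $v(F'_K)=\kappa\,\Psi v(F'_0)$, where $\kappa$ does not depend on $F'$ and has positive constant term. Substituting back gives $\kappa^\vee\kappa=1$.

By (\ref{dual}) and Lemma \ref{trivial}, the derived dual of $\iota^*Q$ is a complex of $\cA$-modules with fibres $(\iota^*Q_K)^\vee$ and $Q_0^\vee$. Applying the formula to it gives $\kappa=\kappa^\vee$. Hence $\kappa=1$. The statement for $\cA^{op}$ follows by duality. $\square$

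\bigskip\noindent
Assume now that $(p-1)D\in\NS$. Change the identification of the special fibre, tensoring all reductions with the line bundle $(1-p)D$. Since $\Psi(xe^{-pD})=\Psi(x)e^{-D}$, and by (\ref{shift}), parts (2) and (3) of Proposition \ref{root} become
\begin{equation}\label{normalized}
v^D(F_K)=\Psi v^D(F_0),\qquad \nu\big((t-hD)\cdot\cL\big)>\frac1{p-1}.
\end{equation}
In particular $\mu^D(F_0)=p\,\mu^D(F_K)$ for sheaves of dimension $n$. Most importantly, \textit{if $v^D(F_K)$ is concentrated in degree $2n$ then $v^D(F_0)=v^D(F_K)$.} This is where condition (c) enters.

\begin{lemma}\label{langton}
Every $D$-semistable twisted sheaf $F_K$ extends to an $\fo$-flat coherent $\cA$-module $F$ with $F_0$ $D$-semistable.
\end{lemma}
\pf Take any flat coherent extension $F$. Replace it by the module of sections of $F_K$ which lie in $F$ at the generic points of the support of $F_0$. This module is coherent, since locally it lies in the $S_2$-hull of $F$ over $\cO_{\cM_\fo}$. Its reduction is pure.

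Now we run Langton's algorithm \cite[proof of 2.B.1]{HL}, starting with $F^0=F$. Let $B^m\subset F^m_0$ be the maximal destabilizing subsheaf, let $G^m$ be the quotient, and put $F^{m+1}=\ker(F^m\to G^m)$. There are exact sequences $0\to G^m\to F^{m+1}_0\to B^m\to0$, so the reductions stay pure.

Suppose that the process does not stop. The slope and multiplicity of $B^m$ are lexicographically nonincreasing, hence eventually constant. From then on $B^{m+1}\subset B^m$ and $G^m\subset G^{m+1}$, with equality in codimension one. The $G^m$ lie in a common reflexive hull, so they stabilize, and after renumbering $F^m_0=B\oplus G$ for all $m$. Then $F^0/F^m$ is a compatible system of flat deformations of $G$ over $\fo/\varpi^m$. By Lemma \ref{exist} it comes from a flat quotient of $F^0$. By (\ref{normalized}) the generic fibre of this quotient destabilizes $F_K$, a contradiction. $\square$

\section{Twisting by locally constant gerbes.}

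\subsection{The universal deformation.}

We return to characteristic zero. Commutative deformations of $M$ are unobstructed. Quantize the universal one \cite{Ko}, \cite{Ye}, and twist the result by the locally constant gerbe $\exp(s\bar\omega)$. This gives a formal deformation over
$$
S=\C[[h,t,s]],\qquad t\in H^{1,1}(M),
$$
whose Kodaira--Spencer map is bijective. Since $HH^1(M)=0$, it is universal. Let $\fm$ be the maximal ideal of $S$.

Modulo $h$ the family is commutative, and $h^{-1}[\,,]$ is the Poisson bracket of a relative symplectic form. Let $\Omega\in H^2(M,\C)\otimes S/h$ be its class. By the local Torelli theorem we can choose the coordinates so that their linear parts are those of Section \ref{algebroids}, and
$$
\Omega\equiv\omega\pm t\quad\text{modulo }\bar\omega.
$$
For $\gamma\in H^2(M,\C)\otimes S$, twist the universal family by the locally constant gerbe $1+\epsilon\gamma$, where $\epsilon^2=0$. The result is the pullback of the family by $1+\epsilon\xi_\gamma$, for a unique derivation $\xi_\gamma$ of $S$. It is $S$-linear in $\gamma$, and $\xi_{\bar\omega}(s)$ is a unit.

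\begin{lemma}\label{fields}
If $(\gamma,\Omega)=0$ in $S/h$, then $\xi_\gamma=h\eta_\gamma$ for a derivation $\eta_\gamma$ with $\eta_\gamma(h)\in hS$, and
$$
\eta_\gamma(\Omega)-\frac{\eta_\gamma(h)}h\,\Omega\equiv\pm\gamma\quad\text{modulo }h.
$$
\end{lemma}
\pf Modulo $h$, the image of $\gamma$ in $H^2(\cO)$ is zero. Choose local sections $f_{ij}$ with $\delta f\equiv\gamma$ modulo $h$. A gauge transformation by $1-\epsilon f_{ij}$ brings the twisted gluing data to the form
$$
G_{ij}(1+\epsilon h\theta_{ij}),\qquad c_{ijk}(1+\epsilon hw_{ijk}),\qquad\text{where }\theta_{ij}=\pm h^{-1}ad\,f_{ij}.
$$
The conditions on a first order variation of gluing data are $S$-linear, and $h$ is not a zero divisor. So $(\theta,w)$ is itself such a variation, and it defines $\eta_\gamma$.

This variation leaves the local algebras unchanged, so $\eta_\gamma(h)\in hS$. Modulo $h$ it reglues the symplectic family by the Hamiltonian vector fields of the $f_{ij}$. This changes the class of the symplectic form by $\pm\epsilon[\delta f]=\pm\epsilon\gamma$. On the other hand, pullback by $1+\epsilon\eta_\gamma$ changes that class by $\epsilon$ times the left hand side of the formula. $\square$

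\bigskip\noindent
A quantization $\cO_h$ is classified by an arc $a:S\to\C[[h]]$. Recall Deligne's description of its class \cite{D2}. Locally in the analytic topology, $h\partial_h$ lifts to derivations of $\cO_h$. Their differences have the form $h^{-1}ad\,f_{ij}$, and the locally constant cocycle $\delta f$ represents $\pm\theta$, where $\theta=h^2\partial_hc(\cO_h)$. By the gauge transformation just used, this says that
\begin{equation}\label{tangent}
h^2\partial_h=\pm\xi_\theta\quad\text{along the arc }a.
\end{equation}

\subsection{Invariant ideals.}

Let $\Theta\subset H^2(M,\Q)$ be a subspace containing $T$. Choose a complement to $\Theta\cap\NS_\Q$ in $\NS_\Q$. Let $u=(u_j)$ be the coordinates of the component of $t-hD$ in this complement. Let $z=(z_j)$ consist of $s$ and the coordinates of the component of $t$ in $\Theta$. Then $S=\C[[h,u,z]]$.

\begin{proposition}\label{dichotomy}
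Let $I\subset S$ be an ideal preserved by $\xi_\gamma$ for all $\gamma\in\Theta$. Then one of the following holds.

(i) For some $r$ the ideal $I$ contains an element
$$
f\equiv h^r+\sum u_jg_j(h,u)\quad\text{modulo }\fm^{r+1},
$$
where the $g_j$ are homogeneous of degree $r-1$.

(ii) $I$ vanishes on the locus $h=u=0$, and on the arc of every quantization with $c(\cO_h)-D\in\Theta_\C((h))$.
\end{proposition}
\pf Let $J$ be the $h$-saturation of $I$. It is preserved by the $\xi_\gamma$ and $\eta_\gamma$ with $\gamma\in\Theta\otimes S$.

\medskip\noindent
\textit{Step 1.} Apply Lemma \ref{fields} to $h\bar\omega$, to a basis of $\Theta^{1,1}$, and to $\omega$, first correcting the last two by multiples of $\bar\omega$ to make them orthogonal to $\Omega$. Look at the components of type $(2,0)$ and $(1,1)$ in the formula of the lemma. After taking $S$-linear combinations we get derivations $X_j$ and $Y$ preserving $J$, such that
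$$
X_jz_l=\delta_{jl},\quad X_jh\in h^2S,\quad X_ju_l\in hS,
$$
$$
Yz_l=0,\quad Yh\in h+h^2S,\quad Yu_l\in u_l+hS.
$$
Their span contains all $\xi_\gamma$ with $\gamma\in\Theta$.

\medskip\noindent
\textit{Step 2.} At the origin $X_j=\partial/\partial z_j$. So the ideal of initial forms of $J$ is stable under these derivatives, and is generated by homogeneous polynomials in $h$ and $u$. If one of them is nonzero at $h=1$, $u=0$, we lift it to $J$ and multiply by a power of $h$ to get (i).

Suppose instead that they all vanish there. Then $J$ is proper. Its image in $S/(h,u)=\C[[z]]$ is a proper ideal stable under all partial derivatives, hence zero. This is the first claim of (ii).

\medskip\noindent
\textit{Step 3.} Let $a$ be an arc as in (ii), parametrized by the coordinate $h$ of $S$. Its tangent vector has the form $(1,0,z^0)$, so it lies in the tangent cone of $J$. Blow up the origin and complete at the corresponding point:
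$$
\widetilde S=\C[[h,w,y]],\qquad u=hw,\quad z=h(z^0+y).
$$
The $h$-saturation $\widetilde J$ of $J\widetilde S$ is a proper ideal, and $a$ factors through $\widetilde S$.

The derivations $hX_j$ and $Y$ extend to $\widetilde S$ and preserve $\widetilde J$. Note that $Yw_l=Y(u_l/h)$ lies in $S$, so it is congruent to a constant $b_l$ modulo $h\widetilde S$. Taking $\widetilde S$-linear combinations, we get $X'_j$ and $Y'$ with
$$
X'_jy_l=\delta_{jl},\quad X'_jh\in h^2\widetilde S,\quad X'_jw_l\in h\widetilde S,
$$
$$
Y'y_l=0,\quad Y'h\in h+h^2\widetilde S,\quad Y'w_l\in b_l+h\widetilde S.
$$
By (\ref{tangent}), along $a$ we have $\partial_h=\phi Y'+\sum\phi_jX'_j$ with Laurent series $\phi,\phi_j$. Applying this to $y$ shows that the $\phi_j$ are power series. Applying it to $h$ shows that $h\phi$ is a unit. Applying it to $w$ then gives $b_l=0$.

So $Y'/h$ is a derivation of $\widetilde S$. It preserves $\widetilde J$, which is saturated. Therefore the image of $\widetilde J$ in $\C[[h]]$ is a proper ideal stable under $\partial_h$, and so it is zero. $\square$

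\section{Proof of the main results.}

Let $E_1,\ldots,E_m$ be $D$-semistable sheaves with Lagrangian supports, such that the classes $\gamma_a=v^D(E_a)$ lie in $H^{2n}(M,\Q)$. Let $\fX$ be the stack of tuples of $D$-semistable sheaves with these classes. It has finite type. By Lemma \ref{lagr} all sheaves in it have Lagrangian support. Fix a type as in Lemma \ref{smooth} for the point $(E_a)$, and let $\fZ\subset\fX$ be the stratum of this type.

\subsection{The flattening ideal.}

Let $L$ be the union of the supports of the $E_a$, and let $\Theta$ be the kernel of $H^2(M,\Q)\to H^2(L,\Q)$. Let $\mathfrak U\subset\fX$ be the locus of tuples on whose support $\Theta$ vanishes. It is the vanishing locus of finitely many sections of a constructible sheaf, so it is open.

We use the following elementary fact. Let $\mathfrak n$ be a nilpotent ideal in a ring $B$, and let $C$ be a $B$-module with $C/\mathfrak nC$ free over $B/\mathfrak n$. Lift a basis to a surjection from a free module onto $C$. The coordinates of the elements of its kernel generate an ideal, the \textit{flattening ideal}. A base change of $C$ is flat if and only if it kills this ideal.

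For every $j$, consider the stack of tuples of modules over the universal deformation modulo $\fm^j$ whose reduction lies in $\mathfrak U$. Apply the above to an affine chart of its stratum of the fixed type. The resulting ideals are compatible and define an ideal $I\subset S$.

\begin{lemma}\label{stable}
$I$ is preserved by $\xi_\gamma$ for all $\gamma\in\Theta$.
\end{lemma}
\pf Put $B=S/(I+\fm^j)$. The stratum is flat over $B$. The pullback of the universal family by $1+\epsilon\xi_\gamma:S\to B[\epsilon]$ is the twist of the constant family by $1+\epsilon\gamma$. For any closed point of $\mathfrak U$, this gerbe is trivial on an analytic neighbourhood of the support. So the twist changes neither the deformation functor of the point nor the complexes $\RHom$. Hence the stratum is still flat, and $\xi_\gamma I\subset I+\fm^j$. $\square$

\bigskip\noindent
Our aim is to exclude case (i) of Proposition \ref{dichotomy}. Suppose that $f\in I$ and $r$ are as in that case.

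\subsection{Choice of a prime.}\label{prime}

Spread $M$, $\omega$, $\NS$ and the $E_a$ out over a smooth $\Z[1/\ell]$-algebra $\Lambda\subset\C$. Define $\fX$ over $\Lambda$ by the same conditions, using $\ell$-adic Mukai vectors. The slope $\mu^D$ differs from the usual slope by a bounded amount, so $\fX$ has finite type over $\Lambda$ by Langer's theorem \cite{La1}. After enlarging and localizing $\Lambda$, we may assume the following for all its points, of any residue characteristic $p>0$.

\begin{enumerate}
\item Conditions (A1) and (A2) hold, and $p>r+2$.
\item The numbers $a_d$ of the geometric fibres of $\fZ$ are constant \cite[9.7, 9.8]{EGA}.
\item $H^2(L',\Z)$ has no $p$-torsion for any closed $L'\subset M$ of pure dimension $n$ and degree at most $\sum\int\gamma_aH^n$. Such $L'$ have finitely many topological types.
\item The universal family modulo $\fm^{r+1}$ is defined over $\Lambda[h,t,s]/\fm^{r+1}$, with bijective Kodaira--Spencer map on every fibre. The linear forms $u_j$ are $\Lambda$-linear combinations of the forms $(t-hD)\cdot\cL$.
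\item The chart used to define $I$ modulo $\fm^{r+1}$ is defined over the same ring. Its coordinate ring modulo $\fm$ is free over $\Lambda$, and $f$ lies in its flattening ideal.
\end{enumerate}

\begin{lemma}
There is a point $\Lambda\to k=\overline{\mathbb F}_p$ at which (A3) holds and $(p-1)D\in\NS$.
\end{lemma}
\pf We follow an argument of Ogus \cite{Og}. Take a point of $\Lambda$ over a number field, and a prime $\ell'>2b_2(M)$. Enlarge the field so that its Galois group acts trivially on $H^2(\Z_{\ell'})/\ell'$, and so that it contains the roots of unity of order $\ell'$ and of order a denominator of $D$. Almost all primes of degree one then have $p\equiv1$ modulo both numbers.

Suppose that (A3) fails at such a prime. By comparison with crystalline cohomology, the trace of Frobenius on $H^2$ is $pa$ for an integer $a$. We have $|a|\leq b_2$ and $a\equiv b_2$ modulo $\ell'$, so $a=b_2$. If this happened at almost all primes of degree one, Chebotarev's theorem would show that $H^2(\Q_{\ell'}(1))$ has trivial semisimplification. Since $h^{2,0}\neq0$, this contradicts the Hodge--Tate decomposition. $\square$

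\bigskip\noindent
Since $\Lambda$ is smooth over $\Z$, this point lifts to an embedding $\Lambda\to W$. Choose an isomorphism $\overline{W[1/p]}\simeq\C$ over $\Lambda$. We are now in the situation of Section 3. The variety $M_0$ is also a fibre of our family, over the composite of $\Lambda\to k$ with the inverse of Frobenius. Let $\cA$ be the algebroid of Proposition \ref{root}, normalized as in (\ref{normalized}).

\subsection{Flatness at the root of unity.}

Take the stack of $m$-tuples of flat $\cA$-modules over $\fo$, and remove from its special fibre the complement of the stack $\fX$ of $M_0$. Let $\fZ'$ be the stratum of the fixed type in what remains.

\begin{proposition}\label{flat}
$\fZ'$ is flat over $\fo$.
\end{proposition}
\pf Let $\fX'$ be the stack over $\C$ of tuples of $D$-semistable twisted sheaves with classes $\gamma_a$.

\medskip\noindent
\textit{Step 1.} Let $L'$ be the support of a tuple of pure sheaves, twisted or not, with classes $\gamma_a$. It is Lagrangian by Lemma \ref{lagr}. By the same lemma and condition 3, the image of $T$ in $H^2(L',\Z)$ is finite of order prime to $p$. So the $\mu_q$-gerbe of Proposition \ref{root}(1) is trivial on $L'$, and on an analytic neighbourhood of it.

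A trivialization gives a twisted line bundle with torsion first Chern class on this neighbourhood. Tensoring with it identifies twisted and untwisted sheaves supported on $L'$. It preserves Mukai vectors, semistability, deformation functors and the complexes $\RHom$. In a family, such trivializations exist \'etale locally on the base, by proper base change. In particular $\fX'$ is open in the stack of all tuples of twisted sheaves.

\medskip\noindent
\textit{Step 2.} Let $Z_d$ be the smooth locus of the reduced union of the $d$-dimensional associated components of $\fZ$. Its connected components correspond to these associated components. Define $Z'_d\subset\fZ'_\C\cap\fX'$ in the same way. By excellence, the formal neighbourhood of a closed point determines whether it lies in $Z_d$, and the multiplicity of the component through it. So untwisting takes points of $Z'_d$ to points of $Z_d$ and preserves multiplicities. Every point of $Z_d$ arises in this way.

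The component of $Z_d$ so obtained does not depend on the trivialization. Indeed, two trivializations differ by an element of $H^1(L',\mu_q)$. By condition 3 it lies in the identity component of $H^1(L',\C^\times)$. Tensoring with the flat line bundles in this component preserves deformation functors. So it moves the point inside $Z_d$, in a connected family.

The component is also a locally constant function on $Z'_d$, because a trivialization serves for all nearby supports. We get a surjection $\pi_0(Z'_d)\to\pi_0(Z_d)$ which preserves multiplicities.

\medskip\noindent
\textit{Step 3.} Every closed point of $\fX'$ is defined over a finite extension of $K$. By Lemma \ref{langton} and (\ref{normalized}), it specializes to a tuple of $D$-semistable sheaves on $M_0$ with the same classes $\gamma_a$. So the closure of every associated component of $\fZ'_\C\cap\fX'$ meets the special fibre of $\fZ'$. In the notation of Lemma \ref{count}, Step 2 and condition 2 give
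$$
a'_d\geq a_d(\fZ)=a_d(\fZ'_k).
$$
Hence $\fZ'$ is flat. $\square$

\subsection{End of proofs.}

\noindent
\textbf{Proof of Theorem \ref{main} and of Theorem \ref{second}(3), (4).} The ring $\fo/\fa^{r+1}$ is a $k$-algebra, and $\cA/\fa$ is trivial. By condition 4 and induction on the powers of $\fa$, the deformation $\cA/\fa^{r+1}$ is the pullback of the truncated universal family of $M_0$ by a homomorphism
$$
\phi:k[h,t,s]/\fm^{r+1}\to\fo/\fa^{r+1},\qquad\phi(\fm)\subset\fa.
$$
By Proposition \ref{flat} and condition 5 we have $\phi(f)=0$. But $\nu(\phi(h))=1/(p-1)$, while $\nu(\phi(u_j))>1/(p-1)$ by (\ref{normalized}). So $\phi(f)$ is represented by an element of valuation
$$
\frac r{p-1}<\frac{r+1}p,
$$
and is nonzero. This contradiction shows that case (ii) of Proposition \ref{dichotomy} holds.

Let $c(\cO_h)-D$ vanish on $L$. Then for every $j$ the stratum for $\cO_h/h^j$ is flat over $\C[h]/h^j$ near the point $(E_a)$. Its special fibre is smooth there, so the stratum is smooth over the base. Hence the point lifts to a compatible system of sections, and the limit is a tuple of quantizations. For $m=1$ this shows that (c) implies (a). Together with Lemma \ref{first}, it proves Theorem \ref{main}.

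The differentials of the minimal complexes $\RHom$ vanish on the stratum near our point. Taking $m=1$ or $2$ we get Theorem \ref{second}(3). The same lifting argument over the locus $h=s=u=0$, which parametrizes the ordinary deformations of $M$ with $\Omega\in\Theta_\C$, gives (4). $\square$

\bigskip\noindent
\textbf{Proof of Corollary \ref{irred}.} Necessity is the theorem of Baranovsky and Ginzburg recalled in the introduction. Conversely, vanishing of $\tau(E)$ in degree $2n+2$ means that $v_{n+1}(E)=c(\cO_h)v_n(E)$. Since $T$ annihilates $v_n(E)$, the rational class $v_{n+1}(E)$ equals $Dv_n(E)$ for some $D\in\NS_\Q$. By Lemma \ref{lagr}(2), $c(\cO_h)-D$ vanishes on $L$. On sheaves with support $L$, the slopes $\mu^D$ and $\mu^0$ differ by a constant. So Theorem \ref{main} applies. $\square$

\bigskip\noindent
\textbf{Proof of Theorem \ref{second}(1), (2).} We use arbitrarily large primes as in Section \ref{prime}; conditions 4 and 5 are not needed. By Step 1 of Proposition \ref{flat} and Lemma \ref{langton}, any tuple in $\fX(\C)$ can be twisted, and then extended to a tuple of flat $\cA$-modules whose reduction lies in $\fX$.

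(1) Take $m=1$, and suppose that some sheaf in $\fX(\C)$ is not Cohen--Macaulay. Choose such a sheaf $E$ and $i>n$ so that $\mathcal Ext^i(E,\cO)$ has the largest possible dimension $d$. Then $0\leq d<n$. Recall that $\fX$ has finite type over $\Lambda$. After localizing $\Lambda$, the sheaves $\mathcal Ext^i(-,\cO)$ at all its geometric points therefore have dimension at most $d$, and their degrees in dimension $d$ are bounded independently of $p$.

Let $F$ be the $\cA$-module obtained from $E$, and let $G$ be the quotient of $\mathcal Ext^i_\cA(F,\cA)$ by its $\varpi$-power torsion. Then $G_K$ has dimension $d$, and $G_0$ is a subquotient of $\mathcal Ext^i(F_0,\cO)$. By Proposition \ref{root}(2),
$$
\deg G_0=p^{n-d}\deg G_K\geq p.
$$
For large $p$ this contradicts the bound.

(2) Take $m=2$, and let $F,F'$ be the modules obtained from $E,E'$. Since $Fr^*\cL=\cL^p$, semicontinuity gives
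$$
\dim\Ext^i(E,E'\otimes\cL)\leq\dim\Ext^i(F_0,F'_0\otimes\cL^p).
$$
The sheaves $\mathcal Ext^j(F_0,F'_0)$ belong to a bounded family over $\Lambda$. So for large $p$, Serre vanishing identifies the group on the right with $H^0(\mathcal Ext^i(F_0,F'_0)\otimes\cL^p)$. By (1), after localizing $\Lambda$ the sheaf $F_0$ is Cohen--Macaulay of codimension $n$. Hence this group is zero for $i>n$. $\square$

\end{document}
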